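\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\def\rn{\mathbb R}
\def\hn{\mathbb H^n}
\def\D{\mathcal D}
\def\E{\mathcal E}
\def\G{\mathcal G}
\def\K{\mathcal K}
\def\M{\mathcal M}
\def\U{\mathcal U}
\def\X{\mathcal X}
\def\Z{\mathcal Z}
\def\bg{\mathbf g}
\def\bR{\mathbf R}
\def\bn{\boldsymbol\nabla}

\begin{document}

\title[The hyperboloidal positive mass theorem and its rigidity]{On the positive mass theorem and its rigidity for asymptotically hyperbolic initial data sets in all dimensions}
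\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the mass vector of a ``hyperboloidal'' end of a complete initial data set with the dominant energy condition satisfies $E\geq|\vec P|$, with equality exactly for slices of Minkowski space. The result holds in every dimension $n\geq3$, without a spin assumption and for every decay rate $\tau>n/2$. The other ends are arbitrary, and a weakly trapped boundary is allowed. In particular, this settles the rigidity problem left open by Hirsch, Khuri, Lesourd and Zhang.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The positive mass theorem makes two assertions about an isolated gravitating system whose matter obeys the dominant energy condition. The first is that the total energy is at least the length of the total momentum. The second describes the case of equality. For asymptotically Euclidean initial data the subject begins with Schoen and Yau \cite{SY79,SY81} and Witten \cite{Wit81}. The argument of \cite{SY81}, based on Jang's equation, was extended to $n\leq7$ by Eichmair \cite{Eic13}. Following the work of Brendle and Wang \cite{BW26a}, the restriction on the dimension was removed in \cite{BW26b,HKLZ26,Tsa26}. The data with $E=|\vec P|$ lie in pp-waves, which need not be flat \cite{HL20,HL24,HZ24,HH25}.

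Here we consider data modelled on the unit hyperboloid in Minkowski space. For spin manifolds the inequality goes back to \cite{Wan01,CH03,CJL04}, and for $k=g$ see also \cite{CD19}. Using Jang's equation, Sakovich \cite{Sak21} proved it for $n=3$ and Lundberg \cite{Lun23} for $4\leq n\leq7$. Lundberg's theorem concerns data with one end and six controlled derivatives, and it yields rigidity when $E=0$ and the data have Wang's asymptotics. Hirsch, Khuri, Lesourd and Zhang \cite{HKLZ26} extended the inequality, for the same class of data, to all dimensions. Tsang \cite{Tsa26} allowed arbitrary further ends when $k=g$. Rigidity under the natural hypothesis $E=|\vec P|$ was proven by Huang, Jang and Martin \cite{HJM20} for $k=g$, and by Hirsch, Jang and Zhang \cite{HJZ24} for spin manifolds. The remaining case is stated as an open problem after \cite[Theorem 1.1]{HKLZ26}. Our result is the following; the terms are defined in Section \ref{SecPrelim}.

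\begin{theorem}\label{ThmMain}
Let $(M^n,g,k)$, $n\geq3$, be a complete initial data set with $\mu\geq|J|_g$, whose boundary is compact and weakly trapped, or empty. Let $(E,\vec P)$ be the mass vector of an asymptotically hyperbolic end of $M^n$. Then $E\geq|\vec P|$. Moreover, the following are equivalent:
\begin{enumerate}
\item $E=|\vec P|$;
\item $(E,\vec P)=0$;
\item $(M^n,g)$ is isometric to an entire spacelike graph in Minkowski space with second fundamental form $k$.
\end{enumerate}
\end{theorem}

The main new assertion is that (1) implies (3), and it is new already for smooth data with one end and no boundary. The inequality also goes beyond \cite{Lun23,HKLZ26}. Nothing is assumed about the other ends, there may be a boundary, only two derivatives of $g$ and one of $k$ are controlled, and $r\mu$ is merely integrable. The only positive mass theorem that we use is the asymptotically Euclidean one with a single end, Theorem \ref{ThmPET}. It is classical for $n\leq7$, while for $n\geq8$ we rely on the preprints quoted above.

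To prove the inequality we solve the regularized Jang equation on a compact domain, so that neither barriers at infinity nor geometric measure theory are needed. The boundary is treated as in Liu and Yau \cite{LY03} and Shi and Tam \cite{ST02}; for $n=3$ this route to the hyperboloidal mass was taken in \cite{CWY16}. Combining the regularized equation with the shielding principle of \cite{LUY24} is an idea of Brendle and Wang \cite{BW26b}.

For rigidity we follow the variational strategy of Huang and Lee \cite{HL20,HL24} and Hirsch and Huang \cite{HH25}, who showed that an asymptotically Euclidean mass minimizer carries a causal Killing field and studied the degenerate elliptic equation for its length. Two points are different here. We obtain the Killing field by separating convex sets, without solving the nonlinear constraint equations, and this permits arbitrary ends and low regularity. Next, we show that the field is null by an integral estimate in the slabs between horospheres. The final step, which excludes non-flat pp-waves by their decay along horospheres, is modelled on \cite{HJZ24}.

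Section \ref{SecPrelim} contains the definitions and the results that we quote. In Section \ref{SecDeform} we construct deformations and the Killing field. In Section \ref{SecRound} we improve the asymptotics, and in Section \ref{SecJang} we apply Jang's equation. Section \ref{SecKilling} shows that the Killing field forces flatness. Theorem \ref{ThmMain} is proven in Section \ref{SecPMT}, and one computation is deferred to the appendix.

\section{Preliminaries}\label{SecPrelim}

\subsection{Initial data and the mass vector}

\begin{definition}
An \emph{initial data set} $(M^n,g,k)$ consists of a connected manifold, possibly with boundary, a $C^2$ Riemannian metric $g$ and a $C^1$ symmetric $(0,2)$-tensor $k$. It is \emph{complete} if it is complete as a metric space. We write $\Phi=(\mu,J)$, where
\[
2\mu=R_g-|k|^2+(\tr k)^2,\qquad J=\diver\big(k-(\tr k)g\big).
\]
For a hypersurface $\Sigma$ we denote by $H$ the divergence of the chosen unit normal, and we set $K=\tr_\Sigma k$. The boundary is \emph{weakly trapped} if on each component one of the functions $\theta=H\pm K$ is everywhere non-positive, where the normal points into $M$. It is \emph{strictly trapped} if $\theta<0$.
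\end{definition}

Let $b=\frac{dr^2}{1+r^2}+r^2g_{\mathbb S^{n-1}}$ be the metric of $\hn$, and write $r=\sinh\rho$, $t=\cosh\rho$. For a pair $\xi=(h,p)$ of symmetric tensors let
\[
|\xi|_*=|h|+|\nabla h|+|\nabla^2h|+|p|+|\nabla p|.
\]

\begin{definition}
An \emph{asymptotically hyperbolic end} is a closed subset $\E\subset M\setminus\partial M$, identified by a diffeomorphism with $\{r\geq r_0\}\subset\hn$, such that $e=(g-b,k-g)$ satisfies $|e|_*=O(r^{-\tau})$ for some $\tau>\frac n2$, and $r(|\mu|+|J|)\in L^1(\E)$.
\end{definition}

Data with a chosen end $\E$ that satisfy the hypotheses of Theorem \ref{ThmMain} will be called \emph{admissible}. We take $r_0$ large. After decreasing $\tau$ we fix exponents with
\begin{equation}\label{EqExponents}
\tfrac n2<\tau<n-1,\qquad n<\beta<2\tau,\qquad\max\{n-1,\tau+1\}<\sigma<n.
\end{equation}
We also fix a cutoff function $\zeta$, supported in the interior of $\E$, with $\zeta=1$ for large $r$.

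The linearization of $\Phi$ at the hyperboloid $(b,b)$, as a function of $e$, is
\[
\D_0(h,p)=\Big(\tfrac12(\diver\diver h-\Delta\tr h)+\tfrac{n-1}2\tr(h+2p),\ \diver p-d\tr p\Big).
\]
On $\E$ we have $\Phi=\D_0e+Q(e)$, where $Q(0)=0$ and, for small $e$ and $e'$,
\begin{equation}\label{EqQ}
|Q(e)-Q(e')|\leq C(|e|_*+|e'|_*)|e-e'|_*.
\end{equation}
A \emph{lapse-shift pair} $Y=(N,X)$ consists of a function and a vector field. It is paired with $f=(a,\alpha)$, a function and a one-form, by $\langle Y,f\rangle=Na+\alpha(X)$. For $V\in\operatorname{span}\{t,x^1,\dots,x^n\}$ let $Y_V=(V,-\nabla V)$ and
\[
\mathbb U(V,\xi)=V(\diver h-d\tr h)+\tr(h+2p)\,dV-(h+2p)(\nabla V,\cdot),
\]
all with respect to $b$. From $\nabla^2V=Vb$ one finds
\begin{equation}\label{EqFlux}
\diver\mathbb U(V,\xi)=2\langle Y_V,\D_0\xi\rangle.
\end{equation}
Hence $\M_\xi(V)=\lim_{r\to\infty}\int_{S_r}\mathbb U(V,\xi)(\partial_\rho)\,d\mu_b$ exists whenever $t\,\D_0\xi$ is integrable, in particular for $\xi=e$. The \emph{mass vector} is given by
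\[
2(n-1)\omega_{n-1}E=\M_e(t),\qquad 2(n-1)\omega_{n-1}P^i=\M_e(x^i),
\]
where $\omega_{n-1}=|\mathbb S^{n-1}|$. Composing the chart with an isometry of $\hn$ acts on $(E,\vec P)$ by the corresponding Lorentz transformation, see \cite{DS21}.

Let $\mathring{\mathcal L}_Zb$ be the trace-free part of $\mathcal L_Zb$. Then
\begin{equation}\label{EqConformal}
\D_0(vb,\mathring{\mathcal L}_Zb)=\big(-\tfrac{n-1}2(\Delta v-nv),\ \diver\mathring{\mathcal L}_Zb\big).
\end{equation}
By \cite[Theorem C and Proposition G]{Lee06}, the right hand side is an isomorphism $C^{2,\alpha}_\delta(\hn)\to C^{0,\alpha}_\delta(\hn)$ in $(v,Z)$ for $-1<\delta<n$ and $0<\alpha<1$. Here the subscript means decay like $t^{-\delta}$. Thus $\D_0$ has a right inverse $\G f=(vb,\mathring{\mathcal L}_Zb)$, which commutes with isometries and satisfies
\begin{equation}\label{EqGreen}
|\G f|_*\leq C_\delta\|f\|_{C^{0,\alpha}_\delta}\,t^{-\delta},\qquad-1<\delta<n.
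\end{equation}
We also use the estimate \cite[Lemma 5.4]{Lee06}
\begin{equation}\label{EqConvolution}
\int_{\hn}t^{-a}e^{-\delta\dist(z,\cdot)}\,d\mu_b\leq Ct(z)^{-a},\qquad n-1-\delta<a<\delta.
\end{equation}

\subsection{The regularized Jang equation}

For a function $f$ let $\gamma=\sqrt{1+|df|^2}$ and
\[
\hat g=g+df\otimes df,\quad\hat A=\gamma^{-1}\nabla^2f,\quad q=\gamma^{-1}(\hat A-k)(\nabla f,\cdot),\quad\mathcal J(f)=\tr_{\hat g}(\hat A-k).
\]
The following facts hold in every dimension. For existence see \cite{AEM11} or \cite[Section 4]{Lun23}. Inequality \eqref{EqSY} comes from the Schoen--Yau identity \cite[(2.23)--(2.25)]{SY81} by discarding non-negative terms, as in \cite{BW26b}.

\begin{proposition}\label{PropJang}
Let $(W,g,k)$ be smooth and compact, $\epsilon>0$ and $f_0\in C^\infty(\partial W)$. If $H>|K|+\epsilon|f_0|$ on $\partial W$ for the outward normal, then $\mathcal J(f)=\epsilon f$ has a smooth solution with boundary values $f_0$. It satisfies $\epsilon|f|\leq\max\{\sup|\tr k|,\epsilon\sup|f_0|\}$ and
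\begin{equation}\label{EqSY}
R_{\hat g}\geq2(\mu-|J|)+2|q|^2_{\hat g}-2\diver_{\hat g}q-C(n)\,\epsilon|f||k|.
\end{equation}
\end{proposition}

\subsection{Asymptotically Euclidean manifolds}

We write $O_\infty(r^{-a})$ for a quantity whose Euclidean derivatives of each order $j\geq0$ are $O(r^{-a-j})$.

\begin{theorem}[{\cite[Theorem 2.1 and Lemma 4.2]{ST02}}]\label{ThmST}
Let $\mathfrak h$ be a smooth positive function on the round sphere of radius $R$, with $\int(\mathfrak h-\frac{n-1}R)>0$. Then $M_+=\{r\geq R\}\subset\rn^n$ carries a scalar flat metric $g_+=u^2dr^2+r^2g_{\mathbb S^{n-1}}$ of negative ADM energy, whose boundary has mean curvature $\mathfrak h$ and for which $u-1=O_\infty(r^{2-n})$.
\end{theorem}

The bounds on the higher derivatives follow from $u-1=O(r^{2-n})$ by interior estimates, since the equation for $u$ is autonomous and uniformly parabolic in the time $\log r$.

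\begin{theorem}[{\cite{SY81,Eic13} for $n\leq7$; \cite[Theorem 1.2]{HKLZ26} for all $n$}]\label{ThmPET}
Let $(M^n,g,k)$, $n\geq3$, be a smooth orientable initial data set without boundary, which outside a compact set is diffeomorphic to the exterior of a ball. Suppose that $g_{ij}-\delta_{ij}=O_\infty(r^{2-n})$, $R_g=O_\infty(r^{-n-1})$, $k$ has compact support and $\mu\geq|J|$. Then $E_{ADM}\geq0$.
\end{theorem}

\section{Deformations and lapse-shift pairs}\label{SecDeform}

Throughout this section $(M,g,k)$ is admissible.

\subsection{The adjoint equation}

A pair $\xi=(h,p)$ of class $C^2\times C^1$ defines the deformation $(g_\epsilon,k_\epsilon)=(g+\epsilon h,k+\epsilon h+\epsilon p)$. We denote derivatives at $\epsilon=0$ by a dot and set, following Corvino and Huang \cite{CH20},
\[
\D\xi=\big(\dot\mu,\ \dot J-\tfrac12h(J^\sharp,\cdot)\big).
\]
On $\E$ we have $|\D\xi-\D_0\xi|\leq Ct^{-\tau}|\xi|_*$. Let $\mathfrak d(a,\alpha)=a-|\alpha|_g$. This function is superadditive and Lipschitz. Since $|J_\epsilon|_{g_\epsilon}=|(1+\epsilon h)^{-1/2}J_\epsilon|_g$, we have
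\begin{equation}\label{EqExpansion}
\mu_\epsilon-|J_\epsilon|_{g_\epsilon}=\mathfrak d(\Phi+\epsilon\D\xi)+O(\epsilon^2|\xi|_*^2)
\end{equation}
if $|\xi|_*$ is bounded, uniformly on the union of $\E$ and any compact set.

Varying $p$ and $h$ separately, we see that $\D^*Y=0$ has the form
\begin{equation}\label{EqKID}
\mathcal L_Xg=-2Nk,\qquad\nabla^2N=(\operatorname{Rm}+k*k)*N+\nabla k*X+k*\nabla X,
\end{equation}
where $*$ stands for linear combinations of contractions. On the hyperboloid these equations read $\mathcal L_Xb=-2Nb$ and $\nabla^2N=Nb$, and $Y_V$ solves them.

\begin{lemma}\label{LemRegularity}
Let $Y$ be a Radon measure that solves $\D^*Y=0$ in the interior of a connected open set $\Omega\subset M$. Then its restriction to the interior has a density which is $C^2$ up to $\partial M$ and solves a linear system
\begin{equation}\label{EqProlong}
\nabla^2Y=\mathcal Q(Y,\nabla Y)
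\end{equation}
whose coefficients are polynomials in $\operatorname{Rm}$, $k$ and $\nabla k$. If $Y$ and $\nabla Y$ vanish at one point, then this density vanishes identically.
\end{lemma}

\begin{proof}
The second derivatives of $X$ are linear combinations of first derivatives of $\mathcal L_Xg$ and curvature terms. So \eqref{EqKID} implies \eqref{EqProlong} for $Y\in W^{2,2}_{loc}$. For a measure, the same manipulation in local coordinates gives $\Delta_{\rn^n}Y=\partial(\mathcal AY)+\mathcal BY$ with $\mathcal A\in C^1$ and $\mathcal B\in C^0$. Hence $Y\in L^p_{loc}$ for $p<\frac n{n-1}$, and repeated $L^p$ estimates give $Y\in W^{2,p}_{loc}$ for all $p<\infty$. Now \eqref{EqProlong} shows that $Y\in C^2$. Along curves, \eqref{EqProlong} is a linear ODE for $(Y,\nabla Y)$ with continuous coefficients. This gives the extension to $\partial M$ and the last assertion.
\end{proof}

\begin{lemma}\label{LemAsymptotics}
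Let $V=0$ or $V=t-x^n$. Suppose that $\D^*Y=0$ on $\E$, that $\int_\E|Y|t^{-\beta}<\infty$, and that
\begin{equation}\label{EqMultiplier}
2\int\langle Y,\D\xi\rangle\,d\mu_g=\M_\xi(V)
\end{equation}
for all $\xi=\zeta\G f$ with $f\in C^\infty_c(\hn)$. Then
\begin{equation}\label{EqAsymptotics}
|Y-Y_V|+|\nabla(Y-Y_V)|\leq CVt^{-\tau}\qquad\text{on }\E.
\end{equation}
In particular, $Y=0$ on $\E$ if $V=0$.
\end{lemma}

\begin{proof}
Let $U=Y-Y_V$ and let $z$ be a point with $\zeta=1$ on $B_1(z)$. Take $f$ supported in $B_1(z)$ with $\|f\|_{C^{0,\alpha}}\leq1$. By \eqref{EqGreen} and the homogeneity of $\hn$, we have $|\G f|_*\leq Ce^{-\sigma\dist(z,\cdot)}$. By \eqref{EqFlux}, $\M_{\G f}(V)=2\int\langle Y_V,f\rangle\,d\mu_b$. So \eqref{EqMultiplier} gives
\[
\Big|\int\langle U,f\rangle\,d\mu_b\Big|\leq CI(z),\qquad I(z)=\int_\E|Y|t^{-\tau}e^{-\sigma\dist(z,\cdot)}\,d\mu_b.
\]
Let $\|U\|_z$ be the supremum of the left hand side over all such $f$. On $\bar B_1(z)$ the inclusion $C^2\subset C^1$ is compact, so $\|U\|_{C^1}\leq\delta\|U\|_{C^2}+C_\delta\|U\|_z$ for every $\delta>0$, with $C_\delta$ independent of $z$. Comparing \eqref{EqProlong} with the system satisfied by $Y_V$, we get $\|U\|_{C^2}\leq C\|U\|_{C^1}+C(Vt^{-\tau})(z)$. Therefore, for large $t$,
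\begin{equation}\label{EqBootstrap}
|U|+|\nabla U|\leq C(Vt^{-\tau}+I).
\end{equation}

We next claim that
\begin{equation}\label{EqVConvolution}
\int_{\hn}Vt^{-\tau}e^{-\sigma\dist(z,\cdot)}\,d\mu_b\leq C(Vt^{-\tau})(z).
\end{equation}
Let $V=t-x^n$, so that $\frac1{2t}\leq V\leq2t$. In the ball model we have $V(z)=|z-z_*|^2/(1-|z|^2)$ for a boundary point $z_*$, the function $t$ is comparable to $(1-|z|^2)^{-1}$, and $2|z-z'|^2=(\cosh\dist(z,z')-1)(1-|z|^2)(1-|z'|^2)$. The triangle inequality gives
\[
V(z')\leq\frac C{t(z)}\big(V(z)t(z')+e^{\dist(z,z')}\big).
\]
Now \eqref{EqVConvolution} follows from \eqref{EqConvolution} with $(a,\delta)=(\tau-1,\sigma)$ and $(\tau,\sigma-1)$, both of which are allowed by \eqref{EqExponents}.

We iterate \eqref{EqBootstrap}. Since $t\leq e^{\dist(z,\cdot)}t(z)$, the integrability of $|Y|t^{-\beta}$ gives $I\leq Ct^{\beta-\tau}$, and so $|Y|\leq Ct^{\beta-\tau}\leq Ct^\tau$. Then $I\leq C$ and $|Y|\leq C(V+1)$. Then $I\leq C(V+1)t^{-\tau}$. If $V\neq0$ it follows that $|Y|\leq CV$, and one more step proves \eqref{EqAsymptotics}.

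If $V=0$, we have shown that $j=(Y,\nabla Y)=O(e^{-\tau\rho})$. In a $b$-parallel frame along a radial geodesic, \eqref{EqProlong} reads $j'=(A+O(e^{-\tau\rho}))j$ with a constant matrix $A$. The system $j'=Aj$ is block triangular. Its diagonal blocks are $N''=N$, $X''=X^\top$, where $X^\top$ is the part orthogonal to $\partial_\rho$, and zero for the remaining first derivatives. Hence the eigenvalues of $A$ are $0$ and $\pm1$. By Gronwall's inequality a nonzero solution cannot be $O(e^{-\tau\rho})$ with $\tau>1$. Thus $Y=0$.
\end{proof}

\subsection{A separation argument}

Let $\Omega\subset M$ be a connected open set containing $\E\cup\partial M$, such that $\Omega\setminus\E$ has compact closure and $\partial_0\Omega=\bar\Omega\setminus\Omega$ is a smooth hypersurface or empty. Such sets exhaust $M$. Let $d$ be a smooth defining function of $\partial M\cup\partial_0\Omega$, positive inside $\Omega$. Let $w>0$ be a continuous function on $\Omega$ that equals $t^{-\beta}$ on $\E$ and $d^{-4}e^{-1/d}$ near $\partial_0\Omega$. Let $\mathcal B$ be the Banach space of continuous pairs $f=(a,\alpha)$ on $\Omega$ with $\sup|f|/w<\infty$. It contains the open convex cone
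\[
\K=\{f\in\mathcal B:\mathfrak d(f)\geq cw\text{ for some }c>0\}.
\]

Choose a smooth function $v_0$, vanishing outside $\Omega$, which equals $-t^{-\beta}$ on $\E$, $-e^{-1/d}$ near $\partial_0\Omega$, and $-d-C_0d^2$ near $\partial M$. Let $\xi_0=(v_0g,0)$. On compact sets we have, for any function $v$,
\begin{equation}\label{EqDv}
\D(vg,0)=\big(-\tfrac{n-1}2\Delta v,0\big)+O(|v|+|dv|).
\end{equation}
At infinity we use \eqref{EqConformal} together with
\begin{equation}\label{EqBarrier}
(\Delta_b-n)t^{-\beta}=(\beta-n)(\beta+1)t^{-\beta}+O(t^{-\beta-2}).
\end{equation}
For large $C_0$ it follows that $\D\xi_0\in\mathcal B$ and
\begin{equation}\label{EqXiZero}
\mathfrak d(\D\xi_0)\geq cw\quad\text{outside a compact subset of }\Omega\setminus\partial M.
\end{equation}
Moreover, $\xi_0$ gives $\dot\theta=-\frac{n-1}2|\nabla d|<0$ on $\partial M$.

Let $\X_0$ be the space of all $\xi$ with support in $\Omega$ such that $|\xi|_*=O(t^{-\tau})$ and $\D\xi=o(t^{-\beta})$ on $\E$, and $\dot\theta=0$ on $\partial M$. It contains the pairs $\zeta\G f$ of Lemma \ref{LemAsymptotics}. Let $\X=\X_0+(0,\infty)\xi_0$. Suppose that
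\begin{equation}\label{EqImproving}
\chi\Phi+\D\xi\in\K\qquad\text{for some }\xi\in\X\text{ and }\chi\in C_c(\Omega).
\end{equation}
We insert $\Phi+\epsilon\D\xi=(1-\epsilon\chi)\Phi+\epsilon(\chi\Phi+\D\xi)$ in \eqref{EqExpansion} and use $|\xi|_*^2\leq Cw$. For small $\epsilon>0$ we obtain
\begin{equation}\label{EqStrict}
\mu_\epsilon-|J_\epsilon|_{g_\epsilon}\geq c\epsilon w\ \text{ on }\Omega,\qquad\theta_\epsilon<0\ \text{ on }\partial M.
\end{equation}
The data are unchanged outside $\Omega$, and $\Phi$ changes by $O(w)$. Hence $(g_\epsilon,k_\epsilon)$ is admissible, with mass functional $\M_e+\epsilon\M_\xi$.

Let $\Lambda$ be a bounded linear functional on $\mathcal B$. On the closure of the compactly supported pairs it is given by a measure $Y$ on $\Omega$ with $\int w|Y|<\infty$, which we call the measure of $\Lambda$. This closure contains $\chi\Phi+\D\xi$ for all $\chi\in C_c(\Omega)$ and $\xi\in\X_0$.

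\begin{proposition}\label{PropStrict}
For every $\Omega$ there are $\xi$ and $\chi$ satisfying \eqref{EqImproving}.
\end{proposition}

\begin{proof}
Otherwise the Hahn--Banach theorem gives $\Lambda$ with $\Lambda>0$ on $\K$ and $\Lambda(\D\xi)\leq0$ for all $\xi\in\X$. As $\X_0$ is a vector space, $\Lambda\circ\D$ vanishes on $\X_0$, and $\Lambda(\D\xi_0)\leq0$. By Lemma \ref{LemRegularity} and Lemma \ref{LemAsymptotics} with $V=0$, the measure of $\Lambda$ vanishes on $\Omega\setminus\partial M$. By \eqref{EqXiZero} there is $f$ with compact support in $\Omega\setminus\partial M$ such that $\D\xi_0+f\in\K$. Then $0<\Lambda(\D\xi_0+f)=\Lambda(\D\xi_0)\leq0$, a contradiction.
\end{proof}

\begin{proposition}\label{PropMultiplier}
Let $V=t-x^n$, and suppose that $(g,k)$ minimizes $\M_e(V)$ among admissible data on $M$ with the same end and chart. Then there is a $C^2$ solution $Y=(N,X)$ of $\D^*Y=0$ on $M$ that satisfies \eqref{EqAsymptotics} and
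\begin{equation}\label{EqCausal}
N\geq|X|,\qquad N\mu+J(X)=0,\qquad X\perp\partial M.
\end{equation}
\end{proposition}

\begin{proof}
Fix $\Omega$. By minimality, the convex cone of all $(\chi\Phi+\D\xi,\M_\xi(V))$ with $\chi\in C_c(\Omega)$ and $\xi\in\X$ does not meet $\K\times(-\infty,0)$. Hence there is $(\Lambda,\lambda)\neq0$ with $\Lambda\geq0$ on $\K$, $\lambda\geq0$ and
\[
\Lambda(\chi\Phi+\D\xi)\leq\lambda\M_\xi(V)\qquad\text{for all }\chi\in C_c(\Omega),\ \xi\in\X.
\]
If $\lambda=0$, then $\Lambda>0$ on the open set $\K$, contrary to Proposition \ref{PropStrict}. So we may take $\lambda=\frac12$. The measure $Y$ of $\Lambda$ then satisfies \eqref{EqMultiplier} for all $\xi\in\X_0$. It annihilates every $\chi\Phi$, so $N\mu+J(X)=0$. It is non-negative on compactly supported $f$ with $\mathfrak d(f)\geq0$, so $N\geq|X|$. Lemmas \ref{LemRegularity} and \ref{LemAsymptotics} give the regularity and \eqref{EqAsymptotics}.

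We turn to $\partial M$. Let $v=-\delta^2\psi(d/\delta)$ in a collar of $\partial M$, where $\psi$ has compact support and $\psi(s)=s^2$ near $0$. Then $(vg,0)\in\X_0$. By \eqref{EqDv}, $\D(vg,0)$ is bounded uniformly in $\delta$ and equals $((n-1)|\nabla d|^2,0)$ on $\partial M$. Letting $\delta\to0$ in \eqref{EqMultiplier}, we see that $N$ gives no mass to $\partial M$, and hence neither does $X$. Next take $\xi=(0,p)$ supported near $\partial M$, with $\tr_{\partial M}p=0$. Then $\xi\in\X_0$, and integration by parts in \eqref{EqMultiplier} leaves $\int_{\partial M}p(X^\top,\nu)=0$, where $X^\top$ is the tangential part and $\nu$ is the unit normal. Thus $X^\top=0$.

Finally, the difference of the pairs obtained from $\Omega\subset\Omega'$ satisfies the hypotheses of Lemma \ref{LemAsymptotics} with $V=0$. It vanishes on $\E$ and therefore on $\Omega$. So the pairs fit together to a pair on $M$.
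\end{proof}

\section{Deformation to round coordinate spheres}\label{SecRound}

The next result replaces the density theorem of \cite{DS21}. It changes the data only in $\E$.

\begin{proposition}\label{PropRound}
Let $(M,g,k)$ be admissible, with $\mu-|J|\geq ct^{-\beta}$ on $\E$ for some $c>0$. By a deformation supported in $\E$ that changes $E$ arbitrarily little, we can obtain admissible data with $\mu>|J|$ on $\E$ and the following properties for large $r$. The data are smooth, $|e|_*=O(r^{-\sigma})$, and $g$ induces the metric $r^2g_{\mathbb S^{n-1}}$ on $S_r$.
\end{proposition}

\begin{proof}
Let $\chi=\chi_R$ be a cutoff function of $t/R$ which equals $1$ for $t\leq R$ and $0$ for $t\geq2R$. Let $e_1=(-t^{-\beta}b,0)$. By \eqref{EqConformal} and \eqref{EqBarrier}, $\mathfrak d(\D_0e_1)\geq c_1t^{-\beta}$ for large $t$, with $c_1>0$. The commutator $f=[\D_0,\chi](e-e_1)$ is supported in $\{R\leq t\leq2R\}$. It is of first order in the first component and of order zero in the second, so $\|f\|_{C^1}\leq CR^{-\tau}$. Set
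\[
e'=\chi e+(1-\chi)e_1-\zeta\G f.
\]
Below, $o(1)$ refers to $R\to\infty$ and is uniform on $\E$. Since $\beta/2<\tau$, \eqref{EqGreen} gives $|\G f|_*+|e'-e|_*\leq o(1)t^{-\beta/2}$. Furthermore,
\begin{equation}\label{EqDePrime}
\D_0e'=\chi\D_0e+(1-\chi)\D_0e_1-[\D_0,\zeta]\G f,
\end{equation}
where the last term is $o(1)$ and is supported in a fixed compact set. Using \eqref{EqQ} we find
\[
\Phi'=\chi\Phi+(1-\chi)\D_0e_1+o(1)t^{-\beta}.
\]
Measuring $J'$ with $g'$ instead of $g$ causes another error $o(1)t^{-\beta}$. Hence $\mu'-|J'|_{g'}\geq c't^{-\beta}$ on $\E$ for large $R$. By \eqref{EqFlux}, $\M_{e'}(t)-\M_e(t)=2\int\langle Y_t,\D_0(e'-e)\rangle$. This tends to zero by \eqref{EqDePrime}, since $t\,\D_0e$ and $t\,\D_0e_1$ are integrable.

Fix $R$. Outside a compact set we have $e'=(vb,p)$, where $v$ and $p$ are smooth and all their derivatives are $O(t^{-\sigma})$, by \eqref{EqGreen} and interior elliptic estimates. We add $(\mathcal L_Zb,0)$ to $e'$, where $Z=-(1-\chi_{R'})\frac{rv}{2t}\partial_\rho$. For large $r$ this cancels the part of $vb$ tangent to $S_r$. The added term lies in the kernel of $\D_0$. Hence it does not change the mass functional, and it changes $\mu-|J|$ by $O(t^{-2\sigma})$ on $\{t\geq R'\}$. For large $R'$ the strict dominant energy condition persists.
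\end{proof}

\section{Jang's equation on a compact domain}\label{SecJang}

The purpose of this section is to prove the following statement.

\begin{proposition}\label{PropQuasiLocal}
Let $\Sigma$ be the round sphere of radius $R$ and let $\mathfrak h$ be as in Theorem \ref{ThmST}. There is $L>0$ such that no smooth, compact and orientable initial data set $(W,g,k)$ with $\mu>|J|$ has both of the following properties:
\begin{enumerate}
\item $\Sigma$ is a component of $\partial W$, on which $H>|K|$ for the outward normal and $\sqrt{H^2-K^2}=\mathfrak h$;
\item every other component of $\partial W$ is strictly trapped or has distance greater than $L$ from $\Sigma$.
\end{enumerate}
\end{proposition}

\subsection{The choice of $L$}

Let $(M_+,g_+)$ be given by Theorem \ref{ThmST}, and let $m<0$ be its energy. Choose $r_*$ so that $\mathsf d=\dist(\cdot,\{r\geq r_*\})$ exceeds $5$ on $\Sigma$. Let $\varsigma$ be $\varsigma_0$ times a fixed non-negative function, compactly supported in the interior of $M_+$, that equals $1$ on $\{0<\mathsf d\leq4\}$. By the Sobolev inequality on $M_+$ we can fix $\varsigma_0>0$ so small that
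\begin{equation}\label{EqSobolev}
\int_{M_+}\varsigma\phi^2\leq\int_{M_+}|d\phi|^2+(n-1)\omega_{n-1}|m|\phi_\infty^2
\end{equation}
whenever $\phi$ differs from a constant $\phi_\infty$ by a function of compact support.

There is $L_0>3$, depending only on $\varsigma_0$ and $n$, with the following property. For every large constant $A$ there is a smooth non-decreasing function $\psi$ with $\psi=0$ on $(-\infty,1]$, $\psi=A$ on $[L_0,\infty)$, and
\begin{equation}\label{EqPsi}
\psi'\leq\frac{\varsigma_0}{4(n-1)}\ \text{ on }[1,3],\qquad\psi'\leq\frac{\psi^2}2\ \text{ on }[3,\infty).
\end{equation}
Indeed, the last condition only says that $1/\psi$ decreases with slope at most $\frac12$. We set $L=L_0+3$ and suppose, for a contradiction, that $(W,g,k)$ exists.

\subsection{The Jang graph}

We first modify the data near the boundary components other than $\Sigma$, so that Proposition \ref{PropJang} applies. Choose $\delta,d_0>0$ such that the strictly trapped components have disjoint distance collars $\{d\leq d_0\}$, not meeting $\Sigma$, whose level sets satisfy $\theta<-2\delta$ for the normal $\nabla d$. Let $\ell(d)$ be the affine function with $\ell(0)=\delta$ and $\ell(d_0)=-\max\{\sup|\tr k|,\delta\}$. In these collars we replace $(g,k)$ by $(e^{2u}g,e^uk)$, where $u=u(d)\in[0,\log2]$ is non-increasing and supported in $\{\ell>\delta/2\}$. This replaces $H$ by $e^{-u}(H+(n-1)u')$, and it multiplies $K$ and $\tr k$ by $e^{-u}$. So the level sets still have $\theta<-\delta$. If $-u'(0)$ is large, the boundary satisfies $H>|K|+\delta$ for the outward normal. Near the remaining components we make the same kind of change, at distance greater than $L$ from $\Sigma$.

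Let $f$ solve $\mathcal J(f)=\epsilon f$, with $f=\pm\delta/\epsilon$ on the components where $\theta=H\pm K<0$, and $f=0$ on the rest of $\partial W$. In a collar with $\theta=H+K$ we have $\mathcal J(\ell/\epsilon)\to-\theta>\delta\geq\ell$ uniformly as $\epsilon\to0$. So $\ell/\epsilon$ is a subsolution for small $\epsilon$, and it lies below $f$ on the boundary of the collar. The maximum principle gives $\epsilon f\geq\ell$. Likewise $\epsilon f\leq-\ell$ in a collar with $\theta=H-K$.

Let $\hat d=\dist_{\hat g}(\cdot,\Sigma)$. Then $|f|\leq\hat d$, and $\hat d$ is at least the original distance to $\Sigma$. For small $\epsilon$ the set $\{\hat d\leq L\}$ therefore avoids the modified regions. On this set $\epsilon|f|\leq\epsilon L$, so after fixing $\epsilon$ small we obtain from \eqref{EqSY}
\begin{equation}\label{EqRHat}
R_{\hat g}\geq2|q|^2-2\diver_{\hat g}q+c,\qquad c>0.
\end{equation}

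We now recall the boundary computation of \cite{LY03}. Let $\nu$ be the outward $g$-unit normal of $\Sigma$. As $f=0$ on $\Sigma$, the metric $\hat g$ induces the round metric there, with unit normal $\hat\nu=\nu/\gamma$ and mean curvature $\hat H=H/\gamma$. On $\Sigma$ the equation for $f$ reads
\[
\gamma^{-2}(\hat A-k)(\nu,\nu)+\gamma^{-1}Hf_\nu-K=0.
\]
Thus $q(\hat\nu)=f_\nu(K-Hf_\nu/\gamma)$, and since $\gamma^2-f_\nu^2=1$,
\begin{equation}\label{EqBoundary}
\hat H-q(\hat\nu)=\gamma H-f_\nu K\geq\sqrt{H^2-K^2}=\mathfrak h.
\end{equation}
Let $W'$ be a smooth, compact and connected domain with $\{\hat d\leq L-1\}\subset W'\subset\{\hat d\leq L\}$. For $\phi$ vanishing on $\partial W'\setminus\Sigma$, \eqref{EqRHat} and \eqref{EqBoundary} give, with respect to $\hat g$,
\begin{equation}\label{EqForm}
\begin{split}
\int_{W'}\big(2|d\phi|^2+R_{\hat g}\phi^2\big)+2\int_\Sigma(\hat H-\mathfrak h)\phi^2&\geq\int_{W'}\big(2|d\phi+\phi q|^2+c\phi^2\big)\\
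&\geq2c'\|\phi\|^2_{H^1(W')}
\end{split}
\end{equation}
for some $c'>0$.

\subsection{Gluing and conformal change}

We attach $(M_+,g_+)$ to $(W',\hat g)$ along $\Sigma$, using Fermi coordinates on both sides, and smooth the corner (compare \cite{Mia02}). Let $s$ be the signed distance, negative in $W'$, and extend $g_+$ smoothly to small $s<0$ in Fermi form. On $\{-\delta'\leq s\leq0\}$ let $g'=\hat g+\chi(s/\delta')(g_+-\hat g)$, where $\chi=1$ near $0$ and $\chi=0$ near $-1$. Elsewhere let $g'$ be $\hat g$ or $g_+$. Then $g'-\hat g=O(\delta')$ on $W'$, while the first derivatives and the tangential second derivatives of $g'$ stay bounded as $\delta'\to0$. In the collar we thus have $R_{g'}=-2\partial_sH_s+O(1)$, where $H_s=O(1)$ is the mean curvature of the level sets and $H_0=\mathfrak h$. The integral of $\phi^2$ over the collar is $O(\delta')\|\phi\|_{H^1(W')}^2$. Integrating by parts in $s$, we see that $\int_{W'}(2|d\phi|^2+R_{g'}\phi^2)\,d\mu_{g'}$ differs from the left hand side of \eqref{EqForm} by $O(\sqrt{\delta'})\|\phi\|^2_{H^1(W')}$. We fix $\delta'$ small and use \eqref{EqSobolev} to get
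\begin{equation}\label{EqCoercive}
\begin{split}
\mathcal I(\phi)&=\int_{W'\cup M_+}\big(2|d\phi|^2+(R_{g'}-\varsigma)\phi^2\big)\,d\mu_{g'}\\
&\geq c'\|\phi\|^2_{H^1(W')}+\int_{M_+}|d\phi|^2-(n-1)\omega_{n-1}|m|\phi_\infty^2.
\end{split}
\end{equation}
Hence $\mathcal I$ has a minimizer $v$ among the functions of finite Dirichlet energy that vanish on $\partial W'\setminus\Sigma$ and have $\phi_\infty=1$. Replacing $v$ by $|v|$ and using the strong maximum principle, we have $v>0$ in the interior and
\begin{equation}\label{Eqv}
R_{g'}-2\Delta v/v=\varsigma.
\end{equation}
Near infinity $v$ is harmonic, so $v-1=O_\infty(r^{2-n})$ and $\mathcal I(v)=2\lim\int_{S_r}\partial_rv$. The ADM energy of $\tilde g=v^{2/(n-1)}g'$ is therefore
\begin{equation}\label{EqNegative}
m-\frac{\mathcal I(v)}{2(n-1)\omega_{n-1}}\leq\frac m2<0.
\end{equation}

\subsection{Shielding}

If $\partial W\neq\Sigma$, we attach a second copy of $W$ to $W\cup M_+$ along $\partial W\setminus\Sigma$ and close its boundary sphere with a ball. In either case we obtain an orientable manifold $M'$ with one end and no boundary. Extend $g'$ from $W'\cup M_+$ to a smooth metric on $M'$, and let $\mathsf d$ again be the distance to $\{r\geq r_*\}$. Let $\varrho$ be a smooth function with $|\varrho-\mathsf d|<1$ and $|d\varrho|\leq2$. The set $\{\varrho\leq L_0\}$ lies in the interior of $W'\cup M_+$. We keep $v$ near this set and extend it to a smooth positive function $v=e^{(n-1)\varphi}$ on $M'$. Let
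\[
\lambda=\psi(\varrho),\qquad\tilde g=e^{2\varphi}g',\qquad\tilde k=e^{-\varphi}\lambda\,\tilde g.
\]
We have $e^{2\varphi}R_{\tilde g}=R_{g'}-2\Delta v/v+n(n-1)|d\varphi|^2$ and $\tilde J=-(n-1)d(e^{-\varphi}\lambda)$. With norms taken with respect to $g'$ on the right, this gives
\[
\begin{split}
2e^{2\varphi}(\tilde\mu-|\tilde J|_{\tilde g})&=R_{g'}-2\frac{\Delta v}v+n(n-1)\big(|d\varphi|^2+\lambda^2\big)-2(n-1)|d\lambda-\lambda\,d\varphi|\\
&\geq R_{g'}-2\frac{\Delta v}v+(n-1)^2\lambda^2-4(n-1)\psi'(\varrho).
\end{split}
\]
On $\{\varrho\leq L_0\}$ this is non-negative by \eqref{Eqv} and \eqref{EqPsi}, because $\varsigma=\varsigma_0$ on $\{1\leq\varrho\leq3\}$. On the compact set $\{\varrho\geq L_0\}$ we have $\lambda=A$, so it is non-negative there too if $A$ is large. Finally, $\tilde k$ has compact support and $R_{\tilde g}=O_\infty(r^{2-2n})$. Now \eqref{EqNegative} contradicts Theorem \ref{ThmPET}, and Proposition \ref{PropQuasiLocal} is proven.\qed

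\section{Geometry of the Killing development}\label{SecKilling}

In this section $(M,g,k)$ is admissible and $Y=(N,X)$ is as in the conclusion of Proposition \ref{PropMultiplier}. Our goal is Proposition \ref{PropFlat}.

\subsection{Setup}

At an interior zero of $N$ we would have $dN=0$, and then $X=0$ and $\nabla X=0$ since $|X|\leq N$. By Lemma \ref{LemRegularity} and \eqref{EqAsymptotics} this is impossible. So $N>0$ on $M^\circ=M\setminus\partial M$, and
\[
\bg=-N^2(dx^0)^2+g_{ij}(dx^i+X^idx^0)(dx^j+X^jdx^0)
\]
is a $C^2$ Lorentzian metric on $\rn\times M^\circ$. By \eqref{EqKID}, the slice $\{x^0=0\}$ with future unit normal $\mathbf n$ has the data $(g,k)$. We identify $Y$ with the Killing field $\partial_0=N\mathbf n+X$, and we extend all fields to be independent of $x^0$. We write $\bR(U_1,U_2,U_3,U_4)=\bg(\bR(U_1,U_2)U_3,U_4)$ for the curvature, and
\[
\eta=-\bg(Y,Y)=N^2-|X|^2\geq0.
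\]

\begin{lemma}[cf.\ \cite{HL24}]\label{LemRicci}
We have $\Ric_\bg=\mu N^{-2}\,Y^\flat\otimes Y^\flat$ and $\mu\eta=0$. In particular, $\Ric_\bg(Y,\cdot)=0$.
\end{lemma}

\begin{proof}
By \eqref{EqCausal}, $N\mu=-J(X)\leq|J||X|\leq\mu N$. Hence $J=-\mu X^\flat/N$ and $\mu\eta=0$. The Einstein tensor $G$ of $\bg$ has $G(\mathbf n,\mathbf n)=\mu$ and $G(\mathbf n,\cdot)|_{TM}=J$. Whenever $k=-\mathcal L_Xg/2N$, the density $\frac12NR_\bg$ of the Hilbert action equals $N\mu+J(X)$ up to a divergence, and the integral of the latter is stationary in $k$. We vary $g$ in a compactly supported direction $h$, keeping $(N,X)$ fixed. Since $N\mu+J(X)=0$, the variation of the volume form does not contribute, and we get
\[
\int\big(N\dot\mu+\dot J(X)\big)\,d\mu_g=-\frac12\int N\langle G|_{TM},h\rangle\,d\mu_g.
\]
Since $\D^*Y=0$, the left hand side equals $\frac12\int h(J^\sharp,X)\,d\mu_g$. So $G|_{TM}=\mu N^{-2}X^\flat\otimes X^\flat$. Altogether $G=\mu N^{-2}Y^\flat\otimes Y^\flat$, which is trace-free.
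\end{proof}

Let $F(U_1,U_2)=\bg(\bn_{U_1}Y,U_2)$. This is a two-form, and it is divergence-free by Lemma \ref{LemRicci}. Its components along $M$ are
\[
\mathsf e=F(\cdot,\mathbf n)=-dN-k(X,\cdot),\qquad B=F|_{TM}=\nabla X^\flat+Nk=\tfrac12dX^\flat.
\]
The normal component of $\diver_\bg F=0$, the definition of $\eta$ and the Bochner formula for Killing fields give
\begin{equation}\label{EqMaxwell}
\diver_g\mathsf e=0,\qquad d\eta=-2\big(N\mathsf e+B(\cdot,X)\big),\qquad\Box_\bg\eta=-2|B|^2+4|\mathsf e|^2,
\end{equation}
where $|B|^2=B_{ij}B^{ij}$. Furthermore $N\Box_\bg\eta=\diver_g(\mathsf a\,d\eta)$, where $\mathsf a=Ng^{-1}-N^{-1}X\otimes X\geq0$. Combining these identities (cf.\ \cite[Section 2]{HH25}) we obtain
\begin{equation}\label{EqEta}
\mathsf L\eta:=\diver_g(\mathsf a\,d\eta+4\eta\,\mathsf e^\sharp)=-\frac{|d\eta|^2}N-\frac2N\big(N^2|B|^2-2|B(\cdot,X)|^2\big)\leq0.
\end{equation}
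Indeed, since $|X|\leq N$, the last bracket is at least $N^2$ times the squared norm of the restriction of $B$ to $X^\perp\subset TM$.

\subsection{The Killing field is null near infinity}

We use horospherical coordinates $(s,y)\in\rn\times\rn^{n-1}$ on $\hn$, in which
\[
V=e^s,\qquad b=ds^2+e^{2s}|dy|^2,\qquad t=\cosh s+\tfrac12e^s|y|^2.
\]
In a slab $\{|s|\leq S\}$ the function $t$ is comparable to $|y|^2$ for large $|y|$. So $g-b$ and $Y-Y_V$ are $O(|y|^{-2\tau})$ there, together with their first derivatives. Let $\Z=\{\eta=0\}\cap M^\circ$.

\begin{lemma}\label{LemSlab}
For every $S$ there is $R$ such that $\{|s|\leq S,\ |y|\geq R\}\subset\Z$.
\end{lemma}

\begin{proof}
Fix $S'>S$, and let $\Psi=|y|(S'^2-s^2)-C_1$ and $D=\{\Psi\geq0\}$. For large $C_1$ the set $D$ lies far out in $\E$ and within the slab $\{|s|\leq S'\}$. On the hyperboloid, $Y_V$ has $\mathsf a=e^{-s}\sum\partial_{y^a}\otimes\partial_{y^a}$, $\mathsf e=0$ and $\eta=0$. So on $D$ we have $|\eta|+|d\eta|+|\mathsf e|=O(|y|^{-2\tau})$ and
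\[
\begin{split}
\mathsf L^*\Psi=\diver_g(\mathsf a\,d\Psi)-4\mathsf e(\nabla\Psi)&=e^{-s}\Delta_y\Psi+O(|y|^{1-2\tau})\\
&\geq(n-2)e^{-S'}C_1|y|^{-2}-C|y|^{1-2\tau},
\end{split}
\]
with $C$ independent of $C_1$. As $2\tau>3$, this is positive for large $C_1$. We integrate the identity
\[
\Psi\mathsf L\eta-\eta\mathsf L^*\Psi=\diver_g\big(\Psi(\mathsf a\,d\eta+4\eta\,\mathsf e^\sharp)-\eta\,\mathsf a\,d\Psi\big)
\]
over $D\cap\{|y|\leq R\}$. The outward flux through $\{\Psi=0\}$ is the integral of $\eta\,\mathsf a(d\Psi,d\Psi)/|d\Psi|\geq0$. The flux through $\{|y|=R\}$ is $O(R^{n-1-2\tau})$, which tends to zero. By \eqref{EqEta} we get $\int_D\eta\,\mathsf L^*\Psi\leq0$. Hence $\eta=0$ on $D$.
\end{proof}

\begin{lemma}\label{LemNull}
The set $\Z$ is invariant under the local flow of any $C^1$ vector field on an open subset of $M^\circ\cap\{X\neq0\}$ that is orthogonal to $X$. For large $t_1$, the set $\E_1=\{t\geq t_1\}$ lies in the interior $\Z^\circ$ of $\Z$.
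\end{lemma}

\begin{proof}
Suppose that a coordinate ball in $\{\eta>0\}$ touches $\Z$ at a point, with conormal $\alpha$. There $d\eta=0$, so Hopf's boundary point lemma applied to \eqref{EqEta} shows that $\mathsf a(\alpha,\alpha)=0$. This means that $\alpha$ annihilates $X^\perp$. By Bony's theorem \cite[Th\'eor\`eme 2.1]{Bon69}, a closed set is invariant under any Lipschitz vector field that is annihilated by all such conormals. This proves the first assertion.

By \eqref{EqAsymptotics}, for large $t$ we have
\begin{equation}\label{EqSlope}
X^\perp=\ker(ds-\phi_ady^a),\qquad|\phi|\leq Ce^st^{-\tau}.
\end{equation}
Let $(s_0,y_0)$ be a point with $t=t_0$ large. Consider the ray $y_0+\varrho y_0/|y_0|$, $\varrho\geq0$, or any ray from $y_0$ if $y_0=0$. We lift it to a curve tangent to $X^\perp$ that starts at $(s_0,y_0)$. As long as $|s-s_0|\leq1$ we have $t\geq e^{-1}(t_0+\frac12e^{s_0}\varrho^2)$. Since $e^{s_0}\leq2t_0$, it follows that
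\[
|s-s_0|\leq C\int_0^\infty e^{s_0}\big(t_0+\tfrac12e^{s_0}\varrho^2\big)^{-\tau}d\varrho\leq Ct_0^{1-\tau}<1.
\]
So the lift exists for all $\varrho\geq0$, and $s$ tends to a limit within distance $1$ of $s_0$. By Lemma \ref{LemSlab} the lift enters $\Z$, and by invariance it started in $\Z$.
\end{proof}

\subsection{The leaves}

On $\Z^\circ$, \eqref{EqEta} shows that $B$ vanishes on $X^\perp\times X^\perp$. Hence $X^\perp$ is integrable there, and $\Z^\circ$ is foliated by hypersurfaces of class $C^3$.

\begin{lemma}\label{LemComplete}
The leaves are complete.
\end{lemma}

\begin{proof}
A curve of finite length in a leaf converges to a point $z\in M$. Suppose first that $z\in M^\circ$, so that $X(z)\neq0$. Local flows are homeomorphisms, so $\Z^\circ$ has the invariance property of Lemma \ref{LemNull}. The leaf through any point of $\Z^\circ$ near $z$ therefore contains a graph over a ball of fixed size. It follows that $z$ belongs to the given leaf.

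Suppose next that $z\in\partial M$. We claim that $N(z)>0$. Otherwise $N\geq|X|$ shows that $Y$ and its derivatives along $\partial M$ vanish at $z$. Since $B$ is antisymmetric, $B(z)=0$. By \eqref{EqMaxwell} we have $|B|^2=2|\mathsf e|^2$ on $\Z^\circ$, so $\mathsf e(z)=0$ as well. Then $\nabla Y(z)=0$, contrary to Lemma \ref{LemRegularity}. Thus $X(z)\neq0$. As $X\perp\partial M$, a defining function $d$ of $\partial M$ satisfies $|d'|\leq Cd$ along unit speed curves near $z$ that are orthogonal to $X$. Such a curve cannot reach $\partial M$ in finite length.
\end{proof}

Let $\{e_a\}$ be a local orthonormal frame of $X^\perp$, and let $Z=(Y-2X)/2N^2$. On $\Z^\circ$ the vector $Z$ is null, and $\bg^{-1}=\sum e_a\otimes e_a-Y\otimes Z-Z\otimes Y$.

\begin{lemma}\label{LemParallel}
On $\Z^\circ$ we have $\bn Y=0$, and the leaves are Ricci flat.
\end{lemma}

\begin{proof}
Since $F(\cdot,Y)=-\frac12d\eta=0$ and $F(e_a,e_b)=0$, there is a $C^1$ section $\omega$ of $X^\perp$, which we also view as a one-form, such that
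\[
\bn_UY=\bg(\omega,U)Y-\bg(Y,U)\omega.
\]
Let $\Sigma$ be a leaf. Differentiating $dY^\flat=2\omega\wedge Y^\flat$ shows that $\omega$ is closed on $\Sigma$. From $\diver_\bg F=0$ and $[Y,\omega]=0$ we get $\diver_\bg\omega=0$. Moreover $\bg(\bn_Y\omega,Z)=\bg(\bn_Z\omega,Y)=-|\omega|^2$. This proves the first of the equations
\begin{equation}\label{EqLeaf}
\diver_\Sigma\omega+2|\omega|^2=0,\qquad\Ric_\Sigma=2(\nabla^\Sigma\omega+\omega\otimes\omega).
\end{equation}
For the second, note that the second fundamental form of $\Sigma$ in the spacetime is parallel to the null vector $Y$. By the Gauss equation, $\bR$ restricts to the curvature tensor of $\Sigma$. Hence
\[
0=\Ric_\bg(e_a,e_b)=\Ric_\Sigma(e_a,e_b)-\bR(Y,e_a,e_b,Z)-\bR(Y,e_b,e_a,Z).
\]
As $Y$ is a Killing field, $\bR(Y,e_a,e_b,Z)=-(\bn_{e_a}F)(e_b,Z)=(\nabla^\Sigma\omega+\omega\otimes\omega)_{ab}$, and \eqref{EqLeaf} follows.

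The rest is a known gradient estimate for quasi-Einstein metrics, compare \cite{Cas10}. Locally $\omega=d\varphi$ with $e^{2\varphi}$ harmonic, so \eqref{EqLeaf} is an elliptic system in harmonic coordinates, and its solutions are smooth. Let $\Delta_\omega=\Delta_\Sigma+2\nabla_\omega$. The Bochner formula and \eqref{EqLeaf} give
\[
\Delta_\omega|\omega|^2\geq4|\omega|^4.
\]
If $d$ is the distance in $\Sigma$ from a point $z$, then along minimizing geodesics
\[
(\Delta_\omega d)'\leq-\frac{(\Delta_\Sigma d)^2}{n-2}-2\omega(\nabla d)^2\leq-\frac{(\Delta_\omega d)^2}n.
\]
So $\Delta_\omega d\leq n/d$ in the barrier sense. By Lemma \ref{LemComplete}, the function $(R^2-d^2)^2|\omega|^2$ attains its maximum on $\{d\leq R\}$. The two inequalities show that this maximum is at most $C(n)R^2$. Letting $R\to\infty$ we get $\omega(z)=0$.
\end{proof}

\begin{lemma}\label{LemGlobal}
We have $\Z^\circ=M$, and in particular $\partial M=\emptyset$. Every leaf is isometric to $\rn^{n-1}$, and outside a compact subset it is a graph $s=s(y)$ in $\E$ such that $s$ has a finite limit and $ds\to0$ as $|y|\to\infty$.
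\end{lemma}

\begin{proof}
Fix $S$. In the slab $\{|s|\leq S+3\}$ the slope in \eqref{EqSlope} satisfies $|\phi|+|\partial\phi|\leq C|y|^{-2\tau}$, which is integrable along rays. Take $R=R(S)$ large and let $|c|\leq S+1$. Every radial ray in $\{|y|\geq R\}$ then has exactly one lift along which $s\to c$. This lift lies in $\E_1$ and satisfies $|s-c|\leq1$. Together these lifts form a graph $\Gamma_c$ over $\{|y|\geq R\}$.

We claim that $\Gamma_c$ lies in a leaf. Suppose that two points are joined by a short curve tangent to $X^\perp$. By integrability, the lifted rays through this curve sweep out a surface tangent to $X^\perp$. So the rays through the two points are joined, at radius comparable to $\varrho$, by a curve tangent to $X^\perp$ of length $O(\varrho)$. Along this curve $s$ changes by $O(\varrho^{1-2\tau})$, so the two rays have the same limit. Thus $\Gamma_c$ coincides locally with a leaf, and it is connected. This proves the claim.

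Let $\U$ be the union of the leaves that meet $\E_1$. By the proof of Lemma \ref{LemNull}, a leaf $\Sigma$ that meets $\E_1\cap\{|s|\leq S\}$ contains one of the graphs $\Gamma_c$. In particular it meets the interior of $\E_1$, and so $\U$ is open. The metric of $\Gamma_c$ tends to $e^{2c}|dy|^2$, so the asymptotic volume ratio of $\Sigma$ is at least one. By Lemmas \ref{LemComplete} and \ref{LemParallel} and the Bishop--Gromov theorem, $\Sigma$ is isometric to $\rn^{n-1}$. In this Euclidean space $\Gamma_c$ is closed and unbounded, and its boundary has diameter at most $C(S)$. Since $n-1\geq2$, the complement of $\Gamma_c$ lies in any ball that contains $\partial\Gamma_c$.

A leaf of $\U$ that is not contained in $\E_1$ meets $\{t=t_1\}$, where $\cosh s\leq t_1$. So one value of $S$ serves for all such leaves. Every point of $\U\setminus\E_1$ is thus within a fixed distance, measured in its leaf, of the compact set $\{|s|\leq S+2,\ |y|=R\}\subset\U$. The exponential map of the leaves is continuous, so $\U\setminus\E_1$ lies in a compact subset of $\U$. As $\E_1$ is closed in $M$, so is $\U$. Hence $\U=M$.
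\end{proof}

\subsection{Flatness}

\begin{proposition}\label{PropFlat}
The boundary of $M$ is empty and $\bg$ is flat.
\end{proposition}

\begin{proof}
We know that $Y$ is parallel and that the leaves are flat. So the only components of $\bR$ that may be nonzero are
\[
T_{cab}=\bR(e_c,Z,e_a,e_b),\qquad A_{ab}=\bR(e_b,Z,Z,e_a).
\]
In these expressions we may replace $Z$ by $-X/N^2$, which is tangent to $M$. By the Gauss equation of $M$, the restriction of $\bR$ to $TM$ is $O(t^{-\tau})$. Lemma \ref{LemGlobal} then shows that on each leaf, with Euclidean coordinates $x$,
\begin{equation}\label{EqDecay}
|T|+|A|=O(|x|^{-2\tau}).
\end{equation}

Let $c(u)$ be a short integral curve of $-X/N^2$. Choose $\{e_a\}$ parallel along $c$ for the connection induced on $X^\perp$, and extend it to be parallel in each leaf. The map $(u,x)\mapsto\exp_{c(u)}(x^ae_a)$, formed with the exponential maps of the leaves, is of class $C^1$. We pull everything back by it. Since $dX^\flat=2B=0$ we have $X^\flat=-du$, and so $\partial_u=Z$ modulo $Y$ and the vectors $e_a=\partial_{x^a}$. Because $\bg(\bn e_a,Y)=0$, we can write
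\[
\bn e_a=\sum_b\varpi_{ab}\,du\otimes e_b+\vartheta_a\otimes Y,
\]
where $\varpi_{ab}$ and the one-forms $\vartheta_a$ are continuous and $\varpi=0$ at $x=0$. The structure equations hold in the sense of distributions.

They give $\partial_c\varpi_{ab}=T_{cab}$. By the first Bianchi identity and $\Ric_\bg(Z,e_b)=0$, the two-form $\varpi$ is closed and coclosed on each leaf. So its components are harmonic, with gradients tending to zero by \eqref{EqDecay}. Hence $\varpi=0$ and $T=0$.

The remaining structure equation is now $d\vartheta_a=\sum_bA_{ab}\,dx^b\wedge du$. Applying $d$ gives $\partial_cA_{ab}=\partial_bA_{ac}$. As $A$ is continuous, this holds in the sense of distributions on each leaf. In particular $A_{ab}-(\tr A)\delta_{ab}$ is divergence-free. We test this with $\chi(x/R)x$, where $\chi\geq0$ is a cutoff function equal to $1$ near the origin. By \eqref{EqDecay},
\[
(n-2)\int_{\rn^{n-1}}\chi(x/R)\tr A\,dx=O(R^{n-1-2\tau})\longrightarrow0.
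\]
On the other hand, $\tr A=\Ric_\bg(Z,Z)=\mu N^{-2}\geq0$. Hence $\tr A=0$, and $\Delta A_{ab}=\partial_a\partial_b\tr A=0$. By \eqref{EqDecay} we conclude that $A=0$.
\end{proof}

\section{The positive mass theorem}\label{SecPMT}

\subsection{The inequality $E\geq|\vec P|$}

\begin{theorem}\label{ThmPositivity}
Admissible data satisfy $E\geq|\vec P|$.
\end{theorem}

\begin{proof}
Suppose not. After a boost of the chart we have $E<0$. The end $\E$ is simply connected, so it lifts to the orientation cover, and we may assume that $M$ is orientable. By Proposition \ref{PropStrict} and \eqref{EqStrict} we may assume that $\mu-|J|\geq ct^{-\beta}$ on $\E$ and that $\partial M$ is strictly trapped. We may then assume that the data are as in the conclusion of Proposition \ref{PropRound}, still with $E<0$.

On $S_r$ we now have $H^2-K^2=(n-1)^2r^{-2}+O(r^{-\sigma})$, and $\sigma>2$. For large $r$ it follows that $H>|K|$ and that $\mathfrak h=\sqrt{H^2-K^2}$ satisfies $\mathfrak h-\frac{n-1}r=O(r^{1-\sigma})$. Hence
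\[
\frac{n-1}r-\frac r{n-1}\mathfrak h^2=2\Big(\frac{n-1}r-\mathfrak h\Big)+O(r^{3-2\sigma}).
\]
The spheres are round, and $2\sigma>n+2$ by \eqref{EqExponents}. So Lemma \ref{LemEnergy} gives
\[
\lim_{r\to\infty}\int_{S_r}\Big(\frac{n-1}r-\mathfrak h\Big)=(n-1)\omega_{n-1}E<0.
\]
Fix a large $R$ for which this integral is negative, and let $L$ be given by Proposition \ref{PropQuasiLocal}.

By completeness there is a smooth, compact and connected domain $W\subset M\setminus\{r>R\}$ that contains $\partial M$ and all points of $M\setminus\{r>R\}$ within distance $L+1$ of $S_R$. Apply Proposition \ref{PropStrict} with $\Omega\supset W$. Multiply the resulting $\xi$ by a cutoff function that equals $1$ outside $\E$ and vanishes near $S_R$. For small $\epsilon$ the deformed data have $\mu>|J|$ on $W$. This holds by \eqref{EqStrict} on $W\setminus\E$, and by continuity on $W\cap\E$. Finally we approximate the data on $W$ in $C^2\times C^1$ by smooth data, without changing them near $S_R$. The result contradicts Proposition \ref{PropQuasiLocal}.
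\end{proof}

\subsection{The case $E=|\vec P|$}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
The inequality is Theorem \ref{ThmPositivity}. Clearly (2) implies (1). If (3) holds, then $E=0$ by Lemma \ref{LemEnergy}, and the inequality gives (2).

Suppose that (1) holds. After a rotation of the chart we have $\M_e(V)=0$ for $V=t-x^n$. By Theorem \ref{ThmPositivity}, $(g,k)$ minimizes $\M_e(V)$ among admissible data. Propositions \ref{PropMultiplier} and \ref{PropFlat} show that $\partial M=\emptyset$ and that $(g,k)$ satisfies the Gauss and Codazzi equations of a hypersurface in a flat spacetime. So the universal cover $\tilde M$ has an isometric immersion into Minkowski space with second fundamental form $k$. Its projection to $\rn^n$ does not decrease lengths. By completeness the projection is a covering map, and hence a diffeomorphism. Thus $\tilde M$ is an entire spacelike graph.

The preimage of $\E$ in $\tilde M\cong\rn^n$ consists of disjoint copies of $\E$, one for each sheet. Each copy is closed and unbounded with compact boundary, so it contains the complement of a ball. Hence there is only one sheet, and $\tilde M=M$. This proves (3).
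\end{proof}

\appendix

\section{The energy in terms of large spheres}

\begin{lemma}\label{LemEnergy}
Let $\E$ be an asymptotically hyperbolic end and write $e=(h,p)$. Then
\[
2(n-1)\omega_{n-1}E=\lim_{r\to\infty}\int_{S_r}\Big(\frac{n-1}r-\frac r{n-1}(H^2-K^2)-\frac1r\tr_{S_r}h\Big)\,d\mu_b.
\]
If the data on $\E$ are induced from Minkowski space, then $E=0$.
\end{lemma}

\begin{proof}
In the hyperboloid, $S_r$ has second fundamental form $\frac trb$, so that $H=(n-1)t/r$ and $K=n-1$. The linearizations of these quantities in the direction $e$ are $\dot K=\tr_{S_r}p$ and
\[
2\dot H=(d\tr h-\diver h)(\partial_\rho)-\frac tr\tr_{S_r}h-\diver_{S_r}\big(h(\partial_\rho,\cdot)|_{S_r}\big).
\]
Up to a divergence on $S_r$ we therefore have
\[
\mathbb U(t,e)(\partial_\rho)=t(\diver h-d\tr h)(\partial_\rho)+r\tr_{S_r}(h+2p)=-2(t\dot H-r\dot K)-\frac1r\tr_{S_r}h.
\]
For the data $(g,k)$,
\[
H^2-K^2=\frac{(n-1)^2}{r^2}+\frac{2(n-1)}r(t\dot H-r\dot K)+O(r^{-2\tau}).
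\]
The error contributes $O(r^{n-2\tau})$ to the integral, and the formula follows.

Now suppose that the data are induced from Minkowski space. The trace-free parts of both second fundamental forms of $S_r$ are $O(r^{-\tau})$, so the Gauss equation gives $R_{S_r}=\frac{n-2}{n-1}(H^2-K^2)+O(r^{-2\tau})$. Linearizing the scalar curvature at the round metric we also have, up to a divergence,
\[
R_{S_r}=\frac{(n-1)(n-2)}{r^2}-\frac{n-2}{r^2}\tr_{S_r}h+O(r^{-2\tau}).
\]
Inserting these two expressions in the formula gives $E=0$.
\end{proof}

\end{document}
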